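\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\T{\mathbb T}
\def\PP{\mathbb P}
\def\EE{\mathbb E}
\def\Q{\mathcal Q}
\def\G{\mathcal G}
\def\A{\mathcal A}
\def\e{\varepsilon}
\def\a{\alpha}
\def\b{\beta}
\def\d{\delta}
\def\cc{\mathfrak c}

\numberwithin{equation}{section}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{fact}[equation]{Fact}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}

\title{Real-analytic Kolmogorov diffeomorphisms of the three-torus\\ are not classified by entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
By theorems of Pesin and Ornstein, area preserving surface diffeomorphisms with property $K$ are classified up to measure-isomorphism by their entropy. We show that this classification fails in the next dimension, even in the real-analytic category. There are continuum many pairwise non-isomorphic volume preserving real-analytic $K$-diffeomorphisms of $\T^3$ with the same entropy. In particular, a real-analytic $K$-diffeomorphism in dimension three need not be Bernoulli. As an application we obtain such a family on every torus of dimension at least three.
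\end{abstract}

\tableofcontents

\section{Introduction}

The \emph{isomorphism problem}, which goes back to John von Neumann \cite{vN}, asks for a way of deciding whether two measure preserving transformations are isomorphic. A transformation has \emph{property $K$} if all its nontrivial factors have positive entropy, and it was once hoped that entropy alone would solve the problem within this class. In the abstract setting the outcome is well known.
\begin{itemize}
\item In 1970 Donald Ornstein proved that entropy is a complete invariant for Bernoulli shifts \cite{O70}.
\item In 1973 he found a $K$-automorphism that is not Bernoulli \cite{O73}. With Paul Shields he then obtained uncountably many non-isomorphic $K$-automorphisms of equal entropy \cite{OS}.
\end{itemize}
For volume preserving diffeomorphisms the answer depends on the dimension.
\begin{itemize}
\item In 1977 Yakov Pesin showed that $K$-diffeomorphisms of surfaces are Bernoulli \cite{Pe}.
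\item Anatole Katok's construction \cite{K80} gives $C^\infty$ counterexamples from dimension five on. Daniel Rudolph found real-analytic ones in dimension five \cite{Ru}.
\item Shilpak Banerjee and Philipp Kunde applied their realization of circular systems to get uncountably many non-isomorphic real-analytic $K$-diffeomorphisms of equal entropy in dimension five \cite{BK}. Marlies Gerber and Kunde proved that isomorphism of $C^\infty$ $K$-diffeomorphisms of $\T^5$ is not Borel \cite{GK}.
\item Adam Kanigowski, Federico Rodriguez Hertz and Kurt Vinhage constructed smooth non-Bernoulli $K$-diffeomorphisms of $\T^4$ \cite{KRV}.
\end{itemize}

All these counterexamples are skew products over a hyperbolic map. As explained in \cite{KRV}, that method cannot reach dimension three, because the fiber maps would be isometries of a circle. For a class of partially hyperbolic diffeomorphisms of $\T^3$, property $K$ is even known to imply the Bernoulli property \cite{PTV}.

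The introduction of \cite{GK} records two questions in the $C^\infty$ category. Is there a non-Bernoulli $K$-diffeomorphism in dimension three? Is there an uncountable family of non-isomorphic $K$-diffeomorphisms of equal entropy in dimension four? We answer both with real-analytic examples, by proving the Ornstein--Shields theorem in the lowest possible dimension.

\begin{maintheorem}\label{A}
There are continuum many real-analytic diffeomorphisms of $\T^3$ that preserve Lebesgue measure, have property $K$, have the same entropy and are pairwise non-isomorphic. None of them is Bernoulli.
\end{maintheorem}

\begin{maintheorem}\label{B}
Theorem \ref{A} holds on $\T^d$ for every $d\ge3$. Hence entropy classifies the volume preserving real-analytic $K$-diffeomorphisms of $\T^d$ if and only if $d\le2$.
\end{maintheorem}

\subsection{Statement of the main result}

Both theorems follow from a more precise statement.

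\begin{maintheorem}\label{C}
There are a Cantor set $\A$ of irrational numbers, a compact interval $I$ and real-analytic Lebesgue measure preserving diffeomorphisms $F_{\a,\d}$ of $\T^3$, $(\a,\d)\in\A\times I$, such that:
\begin{enumerate}
\item Every $F_{\a,\d}$ has property $K$.
\item For each $\a$ the entropy of $F_{\a,\d}$ is a continuous function of $\d$.
\item A measure preserving transformation of a standard probability space has $F_{\a,\d}$ as a factor for at most countably many pairs $(\a,\d)$.
\end{enumerate}
\end{maintheorem}

\subsection{Outline of the paper}

Our diffeomorphisms preserve a closed one-form with a single, very degenerate zero. Its leaves are infinite chains of cells. The cells of a leaf carry labels $y+k\a\in\T$, $k\in\Z$, and the cell with label $y$ has area of order $|y|^{\b-1}$ for a small $\b>0$. The dynamics in a leaf is hyperbolic and drives orbits along the chain. We build a smooth model for it in Section \ref{s:model} and the real-analytic maps in Section \ref{s:real}. Property $K$ is proved in Section \ref{s:hyp}.

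An orbit is delayed in a cell in proportion to its area. Let $q_n$ be the denominators of $\a$. In Sections \ref{s:time} and \ref{s:speed} we show that the phase $q_ny$ turns at a speed determined by the next phase $q_{n+1}y$, and that this effect dominates the random fluctuations. So two orbits that agree at one scale for most of the time must agree at all finer scales. Section \ref{s:proof} derives Theorem \ref{C} from this.

Several ingredients come from earlier work. The slow-down of a toral automorphism is Katok's \cite{K79}, and opening a saddle into a circle of saddle connections goes back to Przytycki \cite{Pr}. We control hyperbolicity with a quadratic form, following Lewowicz \cite{Le}. Real-analytic models of pseudo-Anosov maps were obtained in \cite{Ge,LL}, and approximation with prescribed jets at the singularities is the method of Gerber \cite{Ge}. The coupling argument follows Young \cite{Yo} and Chernov--Dolgopyat \cite{CD}. The idea that a power singularity over a rotation can defeat diffusive fluctuations is from \cite{KRV}. Erratic speeds of random walks in Liouville environments are studied in \cite{DFS}.

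\section{Preliminaries}

We write $\T=\R/\Z$ and let $\mu$ be Lebesgue measure on $\T^3$. For $y\in\T$ the distance to $0$ is $\|y\|$. The letters $C,c$ denote positive constants that may change from line to line. They never depend on $\a$, on $\d\in I$ or on the leaf.

\subsection{Basics in smooth ergodic theory}

Property $K$ is equivalent to triviality of the Pinsker $\sigma$-algebra. The stable manifold of $z$ consists of the points whose forward orbits approach that of $z$ exponentially fast.

\begin{fact}[\cite{Pe}, \cite{LY}]\label{pesin}
Let $F$ be a volume preserving $C^2$ diffeomorphism of a closed manifold. Every set in its Pinsker $\sigma$-algebra agrees mod $0$ with a union of stable manifolds, and also with a union of unstable manifolds. The entropy of $F$ is the integral of the sum of the positive Lyapunov exponents.
\end{fact}

We also use the Denjoy--Koksma inequality \cite{He}. If $q_n$ is a continued fraction denominator of $\a$, then $|\sum_{k<q_n}\varphi(y+k\a)-q_n\int\varphi|$ is at most the total variation of $\varphi$.

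\subsection{Real-analytic approximation with prescribed jets}

Throughout the paper we fix
\[
m=101,\qquad \b=\frac3{2m},\qquad N=1000 .
\]

\begin{lemma}\label{approx}
Let $\varphi\in C^\infty(\T^d)$ and let $S\subset\T^d$ be finite. Then $\varphi$ is a $C^\infty$ limit of trigonometric polynomials having the same $N$-jets on $S$.

Suppose also that $d=2$, that $S$ misses the circle $\{x_2=0\}$, and that $\partial_{x_2}^j\varphi(\cdot,0)$ is a trigonometric polynomial for $j\le N$. Then the $N$-jets along this circle can be kept as well.

If the data depend continuously on a parameter in a compact interval, with distinct points and bounded degrees, then each approximation can be taken continuous in the parameter and of bounded degree.
\end{lemma}

\begin{proof}
Start with a Fej\'er mean of $\varphi$. Restore the jets along the circle by adding $\sum_{j\le N}e_j(x_1)\sin^j2\pi x_2$. The $e_j$ solve a triangular system and are small trigonometric polynomials. Trigonometric polynomials of some fixed degree realize all $N$-jets on $S$, and in the second case we may require them to be divisible by $\sin^{2N}\pi x_2$. Add the one of least norm that restores the jets on $S$.
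\end{proof}

\section{A smooth model on the two-torus}\label{s:model}

\subsection{The surface map}

Let $P=\T^2/\{\pm1\}$, with flat coordinates $\xi=(\xi_1,\xi_2)$. This is a sphere with four corners $p_0=(0,0)$, $p_1=(\frac12,0)$, $p_2=(0,\frac12)$ and $p_3=(\frac12,\frac12)$. Put
\[
S_1\xi=(\xi_1+2\xi_2,\xi_2),\qquad S_2\xi=(\xi_1,\xi_2+2\xi_1),\qquad A=S_2S_1=\begin{pmatrix}1&2\\2&5\end{pmatrix}.
\]
Let $u,s$ be orthonormal expanding and contracting eigencoordinates. Near a corner we center them there and write $u+is=re^{i\theta}$, with $\theta$ taken mod $\pi$. Locally $A$ is the time-one map of $L=\Lambda(u\partial_u-s\partial_s)$, where $\Lambda=\log(3+2\sqrt2)$.

Fix a small $r_0$. Let $\psi_0$ be a function on $P$ that equals $1$ at distance at least $2r_0$ from $p_0$ and $p_3$. Near these two points let it be a smooth function of $r>0$ with
\[
\psi_0=(r/r_0)^{2/3}\ \text{ for } r\le r_0/2,\qquad 0\le b_0:=r\psi_0'/\psi_0\le\tfrac23 .
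\]
Let $g$ be the time-one map of $\psi_0L$ within distance $100r_0$ of $p_0$ and $p_3$, and let $g=A$ elsewhere. It preserves the area $du\,ds/\psi_0$.

At $p_0$ and $p_3$ we use the chart $w=w_1+iw_2=(r/r_0)^{2/3}e^{2i\theta}$. There $\psi_0=|w|$, the area is a constant multiple of $dw_1dw_2$, and $\psi_0L$ becomes
\begin{equation}\label{Vstar}
V_*=\tfrac23\Lambda\big((w_1^2+3w_2^2)\partial_{w_1}-2w_1w_2\partial_{w_2}\big).
\end{equation}

We replace $p_1$ and $p_2$ by boundary circles, with collar coordinates $(r^2/2,\theta)$ at $p_1$ and $(-r^2/2,-\theta)$ at $p_2$. We then glue the two circles by these coordinates into one circle $\cc$. The area form and the Hamiltonian $\Lambda\frac{r^2}2\sin2\theta$ of $L$ are given by the same formulas on both sides of $\cc$. So $g$ is a smooth area preserving diffeomorphism of a torus.

By Moser's theorem \cite{Mo} we identify this torus with the standard $\T^2\ni x=(x_1,x_2)$ so that the normalized area is $dx$, $\cc=\{x_2=0\}$, and near $\cc$ the coordinates $x_1,x_2$ are constant multiples of the two collar coordinates.

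\subsection{Cells}

Cut the torus along $\cc$ and pass to the universal cover $\Sigma=\R\times[0,1]$, with deck transformation $T(x)=x+(1,0)$. The square $[-\frac12,\frac12]^2/\{\pm1\}$ in the coordinates $\xi$ lifts to a chain of \emph{cells} $C_k=T^kC_0$. The boundary arc of $C_k$ where $\xi_1\xi_2\ge0$ is glued to the boundary arc of $C_{k+1}$ where $\xi_1\xi_2\le0$. This fixes the sign of $x_1$. We assign the common arc to $C_{k+1}$ and write $\mathbf k(z)=k$ for $z\in C_k$.

We lift $S_1,S_2,A,g$ so that they fix $p_0\in C_0$. The shear $S_1$ moves a point along a horizontal segment of length less than one, which can leave the square only where $\xi_1\xi_2>0$. So $S_1$ raises $\mathbf k$ by $0$ or $1$, and the same is true of $S_2$. The map $A$ moves each lift of $p_3$ by $T^2$.

\begin{lemma}\label{cells}
If $r_0$ is small, then $g(\overline C_0)\cap\overline C_k=\emptyset$ for $k<0$, and $\{p_0\}$ is the only full orbit in $\overline C_0$. The point $p_*=(\frac14,-\frac14)\in C_0$ satisfies $gp_*=Tp_*$.
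\end{lemma}

\begin{proof}
If neither shear takes a point out of the square, its image $\xi'$ satisfies $|5\xi_1'-2\xi_2'|\le\frac12$. This fails on the closed boundary arc where $\xi_1'\xi_2'\le0$. Hence the first claim holds for $A$, and by compactness for all uniformly close maps.

It follows that a full orbit in $\overline C_0$ meets neither of the two arcs. It therefore stays away from $p_3$ and moves inside the square by the linear map $A$, slowed down near $p_0$. Then $|u|$ grows forwards and $|s|$ grows backwards until the orbit leaves the square, unless $u=s=0$. The last claim is a direct computation.
\end{proof}

\subsection{The isotopy}

\begin{lemma}\label{isotopy}
There are smooth divergence free vector fields $V^0_t$ on $\T^2$, piecewise smooth in $t\in[0,2]$, whose flow from time $0$ to time $2$ is $g$, such that:
\begin{enumerate}
\item Near $p_0$ we have $V_t^0=V_*$ for $t<1$ and $V_t^0=0$ for $t>1$.
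\item Near $\cc$ we have $V_t^0=L$ for $t<1$ and $V_t^0=\partial_{x_1}$ for $t>1$.
\item Some trigonometric polynomial $\Gamma$ with $\Gamma(p_0)\ne0$ vanishes on $\cc$ and on the trajectory of $p_3$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $t<1$ use the Hamiltonian $\Lambda us$, cut off outside neighborhoods of $p_0$ and $\cc$. Call its time-one map $\Phi$. Then $g\Phi^{-1}$ is the identity near $p_0$ and $\cc$.

The paths $A^t$ and $S_2^tS_1^t$, $0\le t\le1$, consist of nonnegative matrices and so are homotopic in $SL_2(\R)$. Undoing $S_i$ near the corners along $S_i^t$ gives a Dehn twist. Hence, relative to neighborhoods of $p_0,p_1,p_2$, the map $g\Phi^{-1}$ is isotopic to a product of Dehn twists about $\{\xi_2=\frac14\}$ and $\{\xi_1=\frac14\}$. Since $p_3$ is not marked, these curves are parallel to the boundary circles at $p_2$ and $p_1$. Each twist is produced by turning its boundary circle once in the direction of $T$.

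We thus get an isotopy from the identity to $g\Phi^{-1}$ satisfying (1) and (2). Moser's argument on the connected complement of $\{p_0\}\cup\cc$ makes it area preserving.

Finally, compose the isotopy with Hamiltonian pushes supported near the moving point $p_3$ and trivial at the initial and final times. In this way its trajectory becomes a polygon contained in finitely many closed geodesics that miss $p_0$. Each of these, and $\cc$, is the zero set of a function $1-\cos2\pi(k\cdot x-\mathrm{const})$. Let $\Gamma$ be the product of these functions.
\end{proof}

\section{Real-analytic realization}\label{s:real}

We write points of $\T^3$ as $(x,Y)$ with $x\in\T^2$ and $Y\in\T$.

\subsection{A function with one degenerate point}

Let $\eta$ be a smooth degree one circle map with $\eta(Y)=Y^m$ near $0$ and $\eta'>0$ elsewhere. For small $\sigma\ge0$ put
\[
\mathfrak h(\sigma,Y)=\tfrac12\big(\eta(Y+\sigma)+\eta(Y-\sigma)\big).
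\]
This is a circle diffeomorphism in $Y$ when $\sigma>0$. Along a level curve of $\mathfrak h$, the derivative of $\log\mathfrak h_Y$ with respect to $\sigma$ is $\partial_Y(\mathfrak h_\sigma/\mathfrak h_Y)$. Near the origin this function is even in $Y$. For $Y\ge0$ and $\zeta=(Y-\sigma)/(Y+\sigma)$ we find
\[
\sigma\,\partial_Y\frac{\mathfrak h_\sigma}{\mathfrak h_Y}=-\frac{(m-1)\zeta^{m-2}(1-\zeta)^2}{(1+\zeta^{m-1})^2}\ge-\frac4m .
\]
Away from $Y=0$ the left side tends to $0$ with $\sigma$. So the lower bound holds for all $Y$ when $\sigma\le\sigma_0$, for some small $\sigma_0$.

Extend $\mathfrak h$ beyond $\sigma_0$ to a smooth path of circle diffeomorphisms equal to the identity for $\sigma\ge1$. Choose a smooth increasing unbounded function $\varsigma$ with $\varsigma(t)=t^4$ for small $t$ and $t\varsigma'/\varsigma\le4$ everywhere. We take $t\varsigma'/\varsigma$ very small where $\varsigma\ge\sigma_0$. For $\d\in I=[\d_0,2\d_0]$, with $\d_0$ small, put
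\[
h^0(x,Y)=\mathfrak h\big(\varsigma(|w|/\d),Y\big)\ \text{ near }p_0,\qquad h^0(x,Y)=Y\ \text{ elsewhere}.
\]
Then $h^0$ is smooth, it equals $Y$ unless $|w|\le C\d$, and along its level sets
\begin{equation}\label{shear}
|w|\frac{d}{d|w|}\log h^0_Y\ge-\frac12 .
\end{equation}

\subsection{Definition of the diffeomorphisms}

Let $\vartheta^0$ be a smooth function on $\R\times\T$ that vanishes near $p_0\in C_0$ and for which $\vartheta^0-x_1$ is periodic. We apply Lemma \ref{approx} three times, with an accuracy chosen after $\d_0$.
\begin{itemize}
\item The field $V_t^0$ is the sum of a constant horizontal field and a Hamiltonian field. Approximate the Hamiltonian, keeping its jets along $\cc$, at $p_0$ and at the current position of $p_3$. This gives divergence free fields $V_t$.
\item Approximate $\vartheta^0-x_1$, keeping its jet at $p_0$. This gives $\vartheta$.
\item Approximate the smooth function $(h^0-Y)/\Gamma^N$, keeping its jet at $(p_0,0)$. Multiplying by $\Gamma^N$ and adding $Y$ gives $h$, which depends continuously on $\d$.
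\end{itemize}
For $\a\in[0,1]$ put $H=h-\a\vartheta$ and
\begin{equation}\label{field}
X_t=h_Y\,V_t-d_xH(V_t)\,\partial_Y .
\end{equation}
Then $\operatorname{div}X_t=0$ and $dH(X_t)=0$. The components of $X_t$ are trigonometric polynomials of bounded degree, piecewise continuous in $t$. Hence the flow of $X_t$ from time $0$ to time $2$ is a real-analytic diffeomorphism $F=F_{\a,\d}$ of $\T^3$ preserving $\mu$. Its lift to $\Sigma\times\T$ preserves the circle valued function $H$.

Near $(p_0,0)$ write $\sigma=|w/\d|^4$ and $\varrho=|Y|+\sigma$. By the choice of $N$ we may assume there that
\begin{equation}\label{error}
|\partial^j(H-h^0)|\le\e\varrho^{m+1}\qquad(|j|\le3),
\end{equation}
with $\e$ as small as we wish. So $h_Y\asymp\varrho^{m-1}$ near $(p_0,0)$, and $h_Y>0$ at all other points.

Consequently each \emph{leaf} $\{H=y\}$ is a graph over $\Sigma$. We identify it with $\Sigma$ and regard $h_Y$ as a function on it. On the leaf $F$ induces the flow map $f=f_y$ of $\dot x=h_YV_t(x)$, which preserves the measure $\nu_y=dx/h_Y$.

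For $z\in\T^3$ let $y(z)$ be the value of $H$ at the lift of $z$ over $C_0$, and let $k_t(z)$ be the index of the cell reached by this lift after $t$ steps. Since $H\circ T=H-\a$, we have
\begin{equation}\label{disint}
y\circ F^t=y+k_t\a,\qquad \mu=\int_\T\nu_y|_{C_0}\,dy .
\end{equation}

\subsection{Estimates on the leaves}

Let $W$ be the interior of $\Sigma$ with the lifts of $p_0$ and $p_3$ removed. We fix small punctured discs around these lifts, independent of $\d_0$, and call them the \emph{ends}. Their complement $W_0$ is the \emph{thick part}. On $W$ we use the metric and the quadratic form
\[
\|\cdot\|^2=\psi_0^{-3}(du^2+ds^2),\qquad \Q=\psi_0^{-3}(du^2-ds^2).
\]
In this metric the ends are flat half-cylinders with coordinates $(\log r,\theta)$. On each leaf put $\psi=\psi_0h_Y$.

\begin{proposition}\label{leaf}
If $\d_0$ is small and the approximations are accurate enough, the following hold on every leaf. The constants depend neither on $\d_0$ nor on the accuracy.
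\begin{itemize}
\item[(H1)] $\psi\le C$ on $W$, $\psi\ge c$ on $W_0$, and $\log\psi$ is $C$-Lipschitz.
\item[(H2)] In the coordinates of the ends, $f-\mathrm{id}$ and its first two derivatives are $O(\psi)$. On $W_0$ the first two derivatives of $f^{\pm1}$ are bounded.
\item[(H3)] $\Q(Df\,v)\ge\Q(v)+c\psi\|v\|^2$ for every tangent vector $v$.
\item[(H4)] In the ends, $w_1\circ f\ge w_1+c\,h_Y|w|^2$.
\item[(H5)] $0\le\mathbf k\circ f-\mathbf k\le C$. An orbit has at most $C$ points in a given cell outside the $p_0$-end.
\end{itemize}
They also hold for $g$, with $h_Y=1$.
\end{proposition}

\begin{proof}
Let $\psi$ be any positive radial function near $p_0$ or $p_3$, and put $b=r\psi'/\psi$. Write $|v|$ for the flat norm of $v=(v_u,v_s)$ and $v_r,v_\theta$ for its orthonormal polar components. The Lie derivative of $\Q$ along $\psi L$, evaluated at $v$, is
\[
2\Lambda\psi\psi_0^{-3}\Big(|v|^2-\tfrac32b_0(v_u^2-v_s^2)\cos2\theta+bv_r^2\Big).
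\]
We have $|v|^2-(v_u^2-v_s^2)\cos2\theta=2v_u^2\sin^2\theta+2v_s^2\cos^2\theta\ge v_\theta^2$. So the bracket is at least
\begin{equation}\label{bracket}
(1-\tfrac32b_0)|v|^2+\tfrac32b_0v_\theta^2+bv_r^2 .
\end{equation}
For $\psi=\psi_0$ this is at least $\frac23|v|^2$. Since $A$ strictly increases $du^2-ds^2$, we get (H3) for $g$. Properties (H1), (H2) and (H4) for $g$ follow from the definitions and \eqref{Vstar}.

Now consider $f$ in a fixed neighborhood of $p_0$. For $H=h^0$, the first two leafwise derivatives of $\log h_Y$ in the cylinder coordinates are bounded independently of $\d$. Indeed, near $(p_0,0)$ they are polynomials in the bounded quantities
\[
w/|w|,\qquad \varrho^{m-1}/H_Y,\qquad |w|^{|i|}\varrho^{j-m}\partial_w^i\partial_Y^jH\quad(|i|+j\le3),
\]
and elsewhere they are bounded by compactness in the variables $(w/\d,Y)$. By \eqref{error}, passing to the actual $H$ changes these derivatives arbitrarily little. This gives (H1) and (H2).

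By \eqref{shear}, $d\log\psi$ is arbitrarily close to $b\,dr/r$ with $b\ge\frac13$. So \eqref{bracket} shows that $h_YV_*=\psi L$ increases $\Q(v)$ at rate at least $c\psi\|v\|^2$. The field $h_Y(V_t-V_t^0)$ has cylinder $C^2$ norm at most $\e\psi$. Integrating in $t$ gives (H3) and (H4).

Away from $p_0$ the map $f$ is $C^N$ close to $g$ in the coordinates $x$. Along $\cc$ and along the trajectory of $p_3$, the fields $h_YV_t$ and $V_t^0$ have the same $(N-1)$-jets. Hence so do $f$ and $g$ at $p_3$ and along $\cc$. Therefore $f-g$ has cylinder $C^2$ norm at most $\e|w|$ in the $p_3$-ends, and flat $C^2$ norm at most $\e$ on $W_0$. So (H1)--(H4) pass from $g$ to $f$.

Finally, $f$ is uniformly close to $g$ on $\Sigma$. By Lemma \ref{cells} and compactness, $\mathbf k$ does not decrease. For the same reason there is $n$ such that every point of a cell outside the $p_0$-end leaves the cell within $n$ steps, forwards or backwards. This gives (H5).
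\end{proof}

We will reduce $\d_0$ and improve the accuracy once more, in Lemma \ref{doeblin}.

\section{Hyperbolicity along the leaves}\label{s:hyp}

\subsection{Distortion and holonomy}

Fix a leaf. The usual estimates for Anosov maps hold once the number of iterates is replaced by
\[
t_n(z)=\sum_{i<n}\psi(f^iz).
\]
We have $t_n(z)\to\infty$. Otherwise (H1) and (H2) would make the orbit converge modulo $T$ to a point of $W$, and $\psi$ would be bounded below along it. By (H1), orbits that stay a bounded distance apart have comparable $t_n$.

By (H2), $\|Df\,v\|=(1+O(\psi))\|v\|$. Together with (H3), this shows that for small $c_0$ the \emph{unstable cone} $\{\Q\ge c_0\|\cdot\|^2\}$ is preserved by $Df$ and the \emph{stable cone} $\{-\Q\ge c_0\|\cdot\|^2\}$ by $Df^{-1}$. In these cones we measure length by $|\Q|^{1/2}$. Vectors in the unstable cone are expanded by a factor $J$ with $1+c\psi\le J\le1+C\psi$.

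For $v$ in the unstable cone, let $|a|_v^2=\max_t\big(-\Q(a+tv)\big)$ measure the component of $a$ transverse to $v$. By (H3),
\begin{equation}\label{normal}
|Df\,a|_{Dfv}\le|a|_v .
\end{equation}
The quantity $K=|\gamma''|_{\gamma'}/\Q(\gamma')$ is comparable to the curvature of a curve $\gamma$ tangent to the unstable cone. By \eqref{normal} and (H2), its value on $f\gamma$ is at most $(K+C\psi)/(1+c\psi)$.

So we fix a large $K_0$, and call a compact $C^2$ curve in $W$ \emph{unstable} if it is tangent to the unstable cone and $K\le K_0$. Images of unstable curves are unstable, and so are straight segments in the direction of $u$. The local coordinate $u$ is monotone on an unstable curve. Hence one of small diameter is short, and a short one meets boundedly many cells.

The derivative of $\log J$ along an unstable curve is $O(\psi)$, and $\sum_{i<n}\psi_i\prod_{i\le j<n}(1+c\psi_j)^{-1}\le C$ for every positive sequence $\psi_i$. It follows that the logarithm of the expansion of $f^n$ varies along $\gamma$ by at most $C\operatorname{length}(f^n\gamma)$. We refer to this as the distortion bound.

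\begin{lemma}\label{holonomy}
There is an invariant foliation of $W$ by \emph{stable curves} tangent to the stable cone. A stable arc of bounded length through $z$ is contracted by $f^n$ by at least the factor $e^{-ct_n(z)}$. The holonomy between nearby unstable curves is $C^1$, and the logarithm of its derivative is uniformly bounded and uniformly H\"older.
\end{lemma}

\begin{proof}
The nested preimages of the stable cones contain a line $E^s$. Its vectors shrink to zero, so it is unique and therefore continuous. Its integral curves contract as stated. They cannot branch: a short unstable arc across the funnel between two branches would have images with diameter tending to zero.

Let $\pi:\gamma\to\bar\gamma$ be a holonomy, $z\in\gamma$ and $\psi_n=\psi(f^nz)$. Let $\angle_n$ be the absolute difference of the values of $\operatorname{artanh}(ds/du)$ on the two image curves at $f^nz$ and $f^n\pi z$. By \eqref{normal} and (H2),
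\[
\angle_{n+1}\le(1-c\psi_n)\angle_n+C\psi_ne^{-ct_n}.
\]
Hence $\angle_n\le Ce^{-ct_n}$, with a smaller $c$. The logarithm of the $n$-th factor of
\[
\prod_{n\ge0}\frac{J(f^nz)}{J(f^n\pi z)}
\]
is thus $O(\psi_ne^{-ct_n})$, and the logarithm of the tail from $n$ on is $O(e^{-ct_n})$.

This product equals $\pi'(z)$. To see this, iterate a tiny arc at $z$ until its length first exceeds a small number $\e$. As the initial arc shrinks, $t_n\to\infty$. The image arc and its partner then have length ratio $1+O(\e)$, since they are nearly straight and their endpoints approach each other. Apply the distortion bound and let $\e\to0$.

For two points of $\gamma$ at distance $d$, iterate until their distance is $\sqrt d$. Then $t_n\ge c\log(1/d)$. The logarithms of the first $n$ factors differ in total by $O(\sqrt d)$, and the tails are $O(d^c)$. This is the H\"older estimate.
\end{proof}

The same lemma holds for $f^{-1}$. The projections along the two foliations therefore give bi-Lipschitz local coordinates on $W$. In particular Hopf's argument applies: a function that is constant along each of the two foliations, off a null set, is almost everywhere constant on the connected surface $W$. Applied to Birkhoff averages, it shows that $g$ is ergodic on $\T^2$.

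\subsection{Property $K$ and entropy}

\begin{proposition}\label{K}
If $\a$ is irrational, then $F_{\a,\d}$ has property $K$. Its entropy is continuous in $\d$.
\end{proposition}

\begin{proof}
By Birkhoff's theorem $t_n(z)$ grows linearly for almost every $z$. The map from a leaf to $\T^3$ has bounded derivative, except near $\cc$, where the derivative is $O(1/r)$. By the Borel--Cantelli lemma almost every orbit approaches $\cc\times\T$ at most polynomially fast. So for almost every $z$ the local stable curve lies in the stable manifold of $z$, and similarly for $F^{-1}$.

By Fact \ref{pesin}, \eqref{disint} and Hopf's argument, the lift of a Pinsker measurable function is almost everywhere a function of $H$. It is invariant under $T$, hence under the rotation by $\a$, and so it is constant.

The form $dH$ is invariant, so the exponent transverse to the leaves vanishes. The only positive exponent is that of the unstable line $E^u$, and by recurrence it may be computed in the metric of the leaves. The entropy is therefore $\int\log\|Df|_{E^u}\|\,d\mu$. The integrand is bounded by (H2). At each point it is continuous in $\d$, because $E^u$ is the only line all of whose backward images lie in the unstable cone.
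\end{proof}

\section{The time spent in a cell}\label{s:time}

From now on $\a$ is irrational. We consider leaves with $y_k:=y+k\a\ne0$ for all $k$, and put
\[
a(y)=\nu_y(C_0),\qquad M_k=\|y_k\|^{1/m-1}.
\]
Near $(p_0,0)$ we have $|H|\le C\varrho^m$. Hence $h_Y\ge c/M_k$ on $C_k$, and $\nu_y(C_k)=a(y_k)\le CM_k$.

\subsection{The space of orbits}

A half-orbit that stays in one cell is not recurrent, by (H4) and (H5). Such orbits form a null set by Poincar\'e's theorem. So along almost every orbit $\mathbf k$ runs from $-\infty$ to $+\infty$, and the orbit meets each \emph{gate} $\{\mathbf k<k\le\mathbf k\circ f\}$ exactly once.

All gates of a leaf have the same measure. As a function of $y$ it is invariant under the rotation, so it is almost everywhere a constant $\kappa>0$. By \eqref{disint} and \eqref{field},
\[
\kappa=\int k_1\,d\mu=\int_0^2\!\!\int_{\T^3}dx_1(X_t)\,d\mu\,dt=\int_0^2\!\!\int_{\T^2}dx_1(V_t)\,dx\,dt .
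\]
Thus $\kappa$ is independent of $\a$ and $\d$.

The normalized measure on a gate defines a probability $\PP=\PP_y$ on the set of orbits. For $\chi\ge0$ the invariant function $\widehat\chi=\sum_{i\in\Z}\chi\circ f^i$ has expectation $\kappa^{-1}\int\chi\,d\nu_y$. In particular, the number $R_k$ of points of an orbit in $C_k$ satisfies
\begin{equation}\label{kac}
\EE R_k=a(y_k)/\kappa .
\end{equation}

\begin{lemma}\label{tails}
For $t\ge2$ we have $\EE[R_k;\,R_k>tM_k]\le CM_k/t$ and $\EE(R_k\wedge tM_k)^2\le CM_k^2\log t$. The probability that an orbit misses $W_0$ in $l$ given consecutive cells is at most $C/l$.
\end{lemma}

\begin{proof}
By (H4) and (H5), the sum of $|w|^2$ over the points of an orbit in the $p_0$-end of $C_k$ is at most $CM_k$. If $R_k>tM_k$ and $t$ is large, then at least half of the $R_k$ points lie in $\{|w|^2\le C/t\}$. This set has measure at most $CM_k/t$, which gives the first bound. Hence $\PP(R_k>tM_k)\le Ct^{-2}$, and the second bound follows.

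An orbit missing $W_0$ in $l$ consecutive cells crosses them inside the $p_3$-ends. By (H4), at least $cl$ of its points there satisfy $|w|^2\le C/l$. Over the $l$ cells this region has total measure at most $C$.
\end{proof}

\subsection{Standard pairs}

Let $U$ be a small square $\{|u|,|s|\le\e_0\}$ centered at $p_*$, and put $U_k=T^kU$. A curve \emph{crosses} $U_k$ if it contains a graph over $[-\e_0,\e_0]$ with $|s|\le\e_0/10$. Near $p_*$ the map $T^{-1}f$ is $C^1$ close to $-A$. So if an unstable curve crosses $U_k$, its image crosses $U_{k+1}$. Fix a smooth probability density supported in $\{|u|<\e_0/4,\ s=0\}$, and let $\rho_k$ be the corresponding measure in $U_k$.

Fix $\ell\ll\e_0$ and a large $K_1$. A \emph{standard pair} is an unstable curve of length between $\ell$ and $2\ell$, together with a probability density whose logarithm has H\"older constant at most $K_1$. Here we use the exponent of Lemma \ref{holonomy}. A \emph{standard family} is a finite measure that is a mixture of standard pairs.

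One iterate replaces a local H\"older constant $K$ by at most $(K+C\psi)/(1+c\psi)$. So the image of a standard pair can be cut into standard pairs. After boundedly many steps in $W_0$ the constant is at most $K_1/2$. We call two measures \emph{equivalent} if they agree on $f$-invariant sets. Cutting, and iterating different pieces different numbers of times, preserves equivalence.

\begin{lemma}\label{doeblin}
If $\d_0$ is small and the approximations are accurate enough, there are $c_1,C>0$ with the following property. Let a standard pair meet $C_j\cap W_0$, and let $k\ge j+C$. Then the pair is equivalent to $c_1\mathcal M+(1-c_1)\G$. Here $\mathcal M$ is a probability on $U_k$ that projects to $\rho_k$ along stable curves, and $\G$ is a standard family of mass one in $\{\mathbf k\le k+C\}$.
\end{lemma}

\begin{proof}
Let $W_D$ be the $D$-neighborhood of $W_0$. We make two observations.

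(a) \emph{For large $D$, consider a standard pair in the part $|u|\le\e_0/2$ of a graph crossing $U_i$, and let $k'>i$. Iterate and cut, stopping each piece when it first meets $\{\mathbf k\ge k'\}$. Then almost every point is stopped, and at least half of the mass is stopped in pieces meeting $W_D$.}

Saturate the set of exceptional points by stable arcs in $U_i$. By Lemma \ref{holonomy}, the resulting set has $\nu_y$-measure at least $c$ times the exceptional mass. A stopped piece that misses $W_D$ lies in a $p_3$-end, since one of its points has just changed cells. So an orbit from the saturated set either has $\mathbf k$ bounded above, or visits a $p_3$-end outside $W_{D-C}$ in a cell within $C$ of $k'$. The first case has probability zero, and the probability of the second tends to $0$ as $D\to\infty$. An orbit meets $U_i$ at most once, so (a) follows. The resulting $D$ depends only on the constants of Proposition \ref{leaf}.

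(b) \emph{A standard pair meeting $W_D$ has an image that crosses some $U_i$ after a bounded number of steps.}

Its curve contains an arc of definite length in a subset of $W$ that is compact modulo $T$. Modulo $T$, these arcs have compact closure in the $C^1$ topology. Take an arc in the closure and consider first the map $g$. The stable saturation of the arc has interior. Since $g$ is ergodic, some interior point of the arc has a forward orbit accumulating on $p_*$ modulo $T$. Hence some image of the arc crosses some $U_i$ with room to spare. By compactness, this happens within a bounded time and within a fixed compact set modulo $T$. On that set $f$ is as close to $g$ as we wish, which proves (b). We now fix $\d_0$ and the approximations.

By (b), a definite part of the given pair becomes a pair as in (a). Apply (a) with $k'=k-C'$, where $C'$ is a large constant. Then apply (b) to the stopped pieces meeting $W_D$, and iterate until they cross $U_k$. On the crossing graph the density is bounded below, and its logarithm has H\"older constant at most $K_1/2$. The lift of $\rho_k$ to this graph has a uniformly H\"older density. So we can subtract a fixed small multiple of it and cut what remains into standard pairs. Scaling down the subtracted parts makes their total mass exactly $c_1$.
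\end{proof}

\subsection{Decay of correlations}

\begin{proposition}\label{decay}
For $k<l$ and $t,t'\ge1$ we have
\[
|\operatorname{Cov}(R_k\wedge t,\,R_l\wedge t')|\le Ctt'(l-k)^{-1/2}.
\]
\end{proposition}

\begin{proof}
We may take $k=0$ and $l=n$ large. Let $\chi_j=\min\{1,n\operatorname{dist}(\cdot,W\setminus C_j)\}$. Then $\widehat\chi_j=R_j$ outside a set of probability $O(1/n)$. So it suffices to estimate the covariance of
\[
\Phi=(\widehat\chi_0\wedge t)/t\qquad\text{and}\qquad\Psi=(\widehat\chi_n\wedge t')/t'.
\]
The function $\chi_j$ equals $1$ on the $p_0$-end of $C_j$. Hence, by (H5), if two orbits are within a small distance $d$ whenever one of them is in $C_j$, their values of $\widehat\chi_j$ differ by at most $Cnd$.

Put $l_0=\lfloor n^{9/10}\rfloor$. Call an orbit \emph{regular} if $\mathbf k$ runs from $-\infty$ to $+\infty$ and the orbit meets $W_0$ in every $l_0$ consecutive cells between $-n$ and $n$. By Lemma \ref{tails}, irregular orbits have probability $O(n/l_0^2)=O(n^{-4/5})$. While a regular orbit crosses $n/5$ of these cells, the sum of $\psi$ along it is at least $cn^{1/10}$.

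\emph{Step 1.} Represent $\PP$ on the gate at $-n$. Outside a set of measure $O(1/n)$ the gate is tiled by flat squares of side $n^{-3}$, which we foliate by segments in the direction of $u$. The conditional measures satisfy the conditions for standard pairs, except that the curves are too short.

Iterate them, cut whenever the length exceeds $2\ell$, and stop each piece when it meets $\{\mathbf k\ge n/4\}$. Discard the pieces without regular points. Each remaining piece has been expanded by at least $e^{cn^{1/10}}$ since passing $C_0$. It is therefore a standard pair, and $\Phi$ varies on it by $O(1/n)$. Replace $\Phi$ by its infimum on each piece.

Thus, up to mass $O(n^{-4/5})$, both $\PP$ and $\Phi\,\PP$ are equivalent to standard families in $\{\mathbf k\le n/4+C\}$ that are dominated by $\PP$ on invariant sets.

\emph{Step 2.} Let $\G$ be such a family, of mass $|\G|$. Put $j_i=\lceil n/4\rceil+3il_0$ for $0\le i\le n/(6l_0)$. At the start of stage $i\ge1$ we have a standard family in $\{\mathbf k\le j_{i-1}+C\}$. Iterate and cut until each piece meets $W_0$. Points that are not stopped before the cell $j_{i-1}+2l_0$ are irregular, and we discard them. To the rest apply Lemma \ref{doeblin} with $k=j_i$, set aside the part $c_1\mathcal M$, and go to the next stage.

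By domination, the discarded points and the irregular points set aside have total mass $O(n^{-4/5})$. At a regular point of $U_{j_i}$, the value of $\Psi$ differs by $O(1/n)$ from its value at the stable projection. The mass left after the last stage is $O(1/n)$. Therefore
\[
\int\Psi\,d\G=|\G|\sum_{i\ge1}c_1(1-c_1)^{i-1}\int\Psi\,d\rho_{j_i}+O(n^{-4/5}).
\]
The sum does not depend on $\G$. Applying this to both families of Step 1 gives $\operatorname{Cov}(\Phi,\Psi)=O(n^{-4/5})$.
\end{proof}

\section{The speed of an orbit}\label{s:speed}

\subsection{The area of a cell}

Let $Z$ be the function on $\T\setminus\{0\}$ with mean zero and
\[
Z'(\theta)=(\b-1)\sum_{i\in\Z}\operatorname{sgn}(\theta+i)|\theta+i|^{\b-2}.
\]
It is real-analytic, and $Z(\theta)\sim\|\theta\|^{\b-1}$ as $\theta\to0$.

\begin{lemma}\label{area}
We have $a(y)\le C\|y\|^{\b-1}$ and $|a'(y)|\le C\|y\|^{\b-2}$. There is $c_*>0$ such that, with $\tau=c_*\d^2$,
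\[
\sum_{i<q}a\Big(\frac{\theta+i}q\Big)=q+q^{1-\b}\big(\tau Z(\theta)+o(1)\big)\qquad(q\to\infty),
\]
uniformly in $\a$ and $\d$, and for $\theta$ in compact subsets of $\T\setminus\{0\}$.
\end{lemma}

\begin{proof}
Consider first the polynomial $\frac12((Y+\sigma)^m+(Y-\sigma)^m)$, with $\sigma=|w/\d|^4$, over the whole $w$-plane. It is odd in $Y$. The substitution $w=\d|y|^{1/(4m)}w'$, $Y=|y|^{1/m}Y'$ shows that its level $y$ has area $c_*\d^2|y|^{\b-1}$, with $0<c_*<\infty$.

For the actual function, $a'(y)=-\int_{C_0}h_{YY}h_Y^{-3}\,dx$. Near the singular point the integrand is $O(\varrho^{1-2m})$, and $\varrho\ge c(|y|^{1/m}+\sigma)$. Elsewhere it is bounded. The same substitution, \eqref{error} and dominated convergence give
\[
a'(y)=\big((\b-1)\tau\operatorname{sgn}y+o(1)\big)|y|^{\b-2}\qquad(y\to0).
\]
This yields the two bounds.

The functions $q^{\b-1}\big(\sum_ia(\frac{\theta+i}q)-q\big)$ have mean zero, since $\int a=1$. Their derivatives are $O(\|\theta\|^{\b-2})$ and converge locally uniformly to $\tau Z'$. As $\|\theta\|^{\b-1}$ is integrable, the functions converge locally uniformly to $\tau Z$.
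\end{proof}

\subsection{Motion of the phases}

Let $q_n$ be the denominators of $\a$. On $\T^3$ we define
\[
\theta_n=q_ny,\qquad G_n=\tau Z(\theta_n),\qquad \omega_n=(-1)^n\frac{\kappa}{q_{n+1}}\big(1-q_{n+1}^{-\b}G_{n+1}\big).
\]

\begin{proposition}\label{speed}
For every $\e>0$ there is $Q$ with the following property. Suppose that $q_n\ge Q$, $q_{n+1}\ge q_n^3$ and $q_{n+2}\ge q_{n+1}^3$. Then for every $\d\in I$ and every integer $0\le t\le q_{n+1}^{1+\b}/\e$,
\[
\mu\big\{\|\theta_n\circ F^t-\theta_n-t\omega_n\|>\e\big\}<\e .
\]
\end{proposition}

\begin{proof}
Write $q=q_{n+1}$. Under $\mu$, the pair consisting of $y$ and the orbit has law $\kappa R_0\,d\PP_y\,dy$. By Lemma \ref{tails} the densities $\kappa R_0$ are uniformly integrable. So we may discard any set of sufficiently small $d\PP_y\,dy$ measure. In particular we may assume $\|qy\|\ge\e'$, where $\e'$ depends only on $\e$. Below, constants may depend on $\e$, and $o(\cdot)$ refers to $Q\to\infty$.

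Let $j\le Cq^{1+\b}$. For $k\le j$, any $q$ consecutive points $y_k$ are within $O(q^{\b-3})$ of the $q$ points of $y+\frac1q\Z$. We call $q$ consecutive indices a \emph{turn}. There are $O(q^\b)$ turns, and $\sum M_k\le Cq$ over each.

\emph{Step 1: fluctuations.} We claim that
\begin{equation}\label{fluct}
\EE\Big|\sum_{k<j}(R_k-\EE R_k)\Big|=o(q).
\end{equation}
By Lemma \ref{tails}, replacing $R_k$ by $R_k\wedge q^{2\b}M_k$ costs $O(q^{1-\b})$. We estimate the variance of the truncated sum.

By Proposition \ref{decay}, the pairs with $|k-l|>q^{1/5}$ contribute at most
\[
Cq^{4\b-1/10}\Big(\sum_{k<j}M_k\Big)^2\le Cq^{2+6\b-1/10}.
\]
This is $o(q^2)$ because $6\b=9/101$.

Each remaining pair contributes at most $CM_kM_l\log q$, by Lemma \ref{tails} and the Cauchy--Schwarz inequality. Write $M_k=M_k'+M_k''$, where $M'_k=M_k$ if $\|y_k\|\le q^{-4/5}$ and $M'_k=0$ otherwise. Over one turn,
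\[
\Big(\sum M_k'\Big)^2\le Cq^{2-8/(5m)},\qquad q^{1/5}\sum(M_k'')^2\le Cq^{2-8/(5m)}.
\]
Grouping the indices into blocks of length $\lceil q^{1/5}\rceil$, we see that these pairs contribute at most
\[
C\log q\sum_{\text{blocks}}\Big(\sum_{k\in\text{block}}M_k\Big)^2\le Cq^{2+\b-8/(5m)}\log q=Cq^{2-1/(10m)}\log q .
\]
This proves \eqref{fluct}.

\emph{Step 2: means.} By Lemma \ref{area}, the sum of $a(y_k)$ over a full turn is $q+q^{1-\b}(G_{n+1}+o(1))$.

For the last, incomplete turn, split $a=a_1+a_2$ with a smooth cutoff, so that $a_1$ is Lipschitz and $a_2$ is supported in $\{\|y\|\le\e''\}$. The sum of $a_2$ over a whole turn is at most $C(\e'')^\b q+o(q)$, and $\int a_2\le C(\e'')^\b$. By the Denjoy--Koksma inequality, a sum of at most $q$ consecutive values of $a_1$ differs from its mean by at most $C(\e'')(q/q_n+q_n)=o(q)$. Since $\e''$ is arbitrary, \eqref{kac} gives
\begin{equation}\label{means}
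\sum_{k<j}\EE R_k=\frac j\kappa\big(1+q^{-\b}G_{n+1}\big)+o(q).
\end{equation}

\emph{Step 3: inversion.} Let $j_\pm$ be the integer part of $\kappa t(1-q^{-\b}G_{n+1})\pm\e q/2$. Since $tq^{-2\b}=o(q)$, \eqref{fluct} and \eqref{means} show that, with probability $1-o(1)$,
\[
R_1+\dots+R_{j_+}>t\qquad\text{and, if }j_->0,\qquad R_0+\dots+R_{j_--1}<t .
\]
As $\mathbf k$ is monotone along orbits, these inequalities give $j_-\le k_t\le j_+$. Finally, $q_n\a=(-1)^n/q+O(q^{-3})$ mod $1$, and the proposition follows from \eqref{disint}.
\end{proof}

\section{Proof of Theorem \ref{C}}\label{s:proof}

\subsection{Linear motions on the two-torus}

Below, $\tau$ and $\tau'$ range over the compact interval $\{c_*\d^2:\d\in I\}$. We use the maximum metric on $\T^2$ and put
\[
E(\eta)=\{(\theta,\theta'):|\tau Z(\theta)-\tau'Z(\theta')|\le\eta\}.
\]

\begin{lemma}\label{linear}
There are a constant $C_1$ and numbers $0<\eta_n\le2^{-n}$ with the following property. Suppose that the numbers $\omega,\omega'$ and the integer $S$ satisfy
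\[
1/S\le|\omega|\le\eta_n/10,\qquad|\omega-\omega'|\le\eta_n|\omega|/10,
\]
and that $S|\omega-\omega'|\ge1$ or $|\tau-\tau'|\ge2^{-n}$. Then for all $\theta,\theta'$ the point $(\theta+t\omega,\theta'+t\omega')$ is within $\eta_n/2$ of $E(\eta_n)$ for at most $C_12^{-n}S$ integers $0\le t<S$.
\end{lemma}

\begin{proof}
Unless $b=0$ and $\tau=\tau'$, the analytic function $\theta\mapsto\tau Z(\theta)-\tau'Z(\theta+b)$ is unbounded on each component of its domain. So its zero set is null. By compactness and Fatou's lemma we can choose $\eta_n$ so that
\[
\operatorname{Leb}\{\theta:\operatorname{dist}((\theta,\theta+b),E(\eta_n))\le\eta_n\}\le2^{-n}
\]
whenever $\|b\|+|\tau-\tau'|\ge2^{-n}$.

Cover $[0,S)$ by blocks of $\lceil1/|\omega|\rceil$ steps. In a block the first coordinate goes once around the circle in steps of at most $\eta_n/10$, and the difference $b$ of the coordinates changes by at most $\eta_n/5$. If $\|b\|+|\tau-\tau'|\ge2^{-n}$ at the start of the block, the proportion of times in question is $O(2^{-n})$. When $|\tau-\tau'|\ge2^{-n}$ this covers all blocks. Otherwise $b$ goes at least once around the circle at constant speed, and the remaining blocks have proportion $O(2^{-n})$.
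\end{proof}

\subsection{Numerical requirements}

Put $C_2=C_1+4$ and choose $n_0$ with $\sum_{n\ge n_0}C_22^{-n}\le\frac12$. Let $Q_n$ be a sequence that grows fast enough for the proof of Lemma \ref{cascade}. The requirements on $Q_n$ depend only on $n$, $\eta_n$ and $\eta_{n+1}$.

Fix the first $n_0$ partial quotients so that $q_{n_0}\ge Q_{n_0}$. Given the first $n\ge n_0$ partial quotients, allow exactly two values of the next one. We require that both resulting values of $q_{n+1}$ exceed $\max\{q_n^3,Q_{n+1}\}$, and that their ratio lies between $1+\eta_n/50$ and $1+\eta_n/20$. Let $\A$ be the Cantor set of numbers obtained in this way.

\subsection{Joinings}

Let $\lambda$ be a joining of $F=F_{\a,\d}$ and $F'=F_{\a',\d'}$, that is, an $F\times F'$-invariant probability with both marginals $\mu$. Here $\a,\a'\in\A$, and primes refer to the second system. Put
\[
B_n=\{(z,z'):|G_n(z)-G_n'(z')|\le\eta_n\}.
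\]

\begin{lemma}\label{cascade}
Let $n\ge n_0$, and suppose that $\a$ and $\a'$ have the same first $n$ partial quotients. If $q_{n+1}\ne q_{n+1}'$ or $|\tau-\tau'|\ge2^{-n}$, then $\lambda(B_n)\le C_22^{-n}$. Otherwise $\lambda(B_n\setminus B_{n+1})\le C_22^{-n}$.
\end{lemma}

\begin{proof}
Let $B$ be the set to be estimated. Put $q=\min\{q_{n+1},q_{n+1}'\}$ and $S=\lceil2q^{1+\b}/(\kappa\eta_{n+1})\rceil$. By invariance,
\[
\lambda(B)=\frac1S\sum_{t<S}\lambda\big\{(F^tz,F'^tz')\in B\big\}.
\]

The density of $y$ is $a(y)\le C\|y\|^{\b-1}$. After removing a set of measure $2\cdot2^{-n}$, we may therefore assume that $\|\theta_{n+1}(z)\|$ and $\|\theta'_{n+1}(z')\|$ exceed a positive number depending only on $n$. Then $G_{n+1}$ and $G_{n+1}'$ are bounded in terms of $n$. So for large $Q_n$ the speeds $\omega=\omega_n(z)$ and $\omega'=\omega_n'(z')$ satisfy the displayed hypotheses of Lemma \ref{linear}.

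We check its last hypothesis for every pair that visits $B$ before time $S$. There is nothing to prove if $|\tau-\tau'|\ge2^{-n}$. If $q_{n+1}\ne q_{n+1}'$, then $|\omega-\omega'|\ge c\eta_n/q\ge1/S$.

In the remaining case the pair leaves $B_{n+1}$ before time $S$. During this time $\theta_{n+1}$ and $\theta_{n+1}'$ move by at most $CSq^{-3}$. So $G_{n+1}$ and $G_{n+1}'$ change by at most $\eta_{n+1}/4$, and they differ by at least $\eta_{n+1}/2$ at time $0$. Hence
\[
S|\omega-\omega'|\ge S\kappa q^{-1-\b}\eta_{n+1}/2\ge1 .
\]

For each $t<S$, apply Proposition \ref{speed} to both systems. Outside a further set of measure $2\cdot2^{-n}$, a visit to $B_n$ at time $t$ forces $(\theta_n+t\omega,\theta_n'+t\omega')$ to be within $\eta_n/2$ of $E(\eta_n)$. Lemma \ref{linear} now gives $\lambda(B)\le(C_1+4)2^{-n}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Parts (1) and (2) are Proposition \ref{K}.

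Let $(\a,\d)\ne(\a',\d')$, and let $n\ge n_0$ be the first index with $q_{n+1}\ne q_{n+1}'$ or $|\tau-\tau'|\ge2^{-n}$. By Lemma \ref{cascade}, every joining satisfies
\[
\lambda(B_{n_0})\le\sum_{i=n_0}^{n-1}\lambda(B_i\setminus B_{i+1})+\lambda(B_n)\le\frac12 .
\]
Now fix a transformation of a standard probability space $X$. For each pair $(\a,\d)$ such that $F_{\a,\d}$ is a factor, pull $G_{n_0}$ back to $X$ by a factor map. Two factor maps define a joining. So any two of these functions differ by more than $\eta_{n_0}$ on a set of measure at least $\frac12$. The space of measurable functions on $X$ is separable for convergence in measure, so there are only countably many of them. This proves (3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
We first find continuum many parameters with the same entropy. This is clear if the entropy is constant in $\d$ for some $\a$. Otherwise, for each $\a\in\A$ it takes a rational value, by Theorem \ref{C}(2). The continuum is not a countable union of smaller sets, so one rational value occurs for continuum many $\a$.

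By Theorem \ref{C}(3), each isomorphism class contains only countably many of these parameters. Hence continuum many classes occur. At most one of them is Bernoulli, by \cite{O70}, and we omit it.
\end{proof}

\section{Further applications}

\subsection{Tori of higher dimension}

We use torus extensions, as Brin, Feldman and Katok did for Bernoulli diffeomorphisms \cite{BFK}.

\begin{proof}[Proof of Theorem \ref{B}]
Let $d>3$. Given $(\a,\d)$, choose $\bar\a\in\R^{d-3}$ so that the translation by $(\a,\bar\a)$ is ergodic on $\T^{d-2}$. Let $\Delta$ be the displacement in $x_1$ of the lift of $F$, which is a real-analytic function on $\T^3$. Put
\[
\widehat F(z,\zeta)=\big(Fz,\ \zeta+\Delta(z)\bar\a\big),\qquad(z,\zeta)\in\T^3\times\T^{d-3}.
\]
This diffeomorphism is real-analytic and preserves Lebesgue measure. It has $F$ as a factor, and by Fact \ref{pesin} it has the same entropy.

Its lift preserves $(H,\zeta-x_1\bar\a)$ and acts as $f_y$ on each level set. As in Proposition \ref{K}, a Pinsker measurable function depends only on the level. It is invariant under the translation by $(\a,\bar\a)$, hence constant. So $\widehat F$ has property $K$.

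By Theorem \ref{C}(3), each isomorphism class contains only countably many of the maps $\widehat F$, and the proof of Theorem \ref{A} applies again. For $d=2$ entropy is a complete invariant by \cite{Pe,O70}, and for $d=1$ there are no $K$-diffeomorphisms.
\end{proof}

\subsection{Absence of a common extension}

Every volume preserving $K$-diffeomorphism of a surface is a factor of the Bernoulli shift of infinite entropy. In contrast, Theorem \ref{C}(3) shows that no transformation of a standard probability space has all real-analytic $K$-diffeomorphisms of $\T^3$ among its factors. Our method does not decide whether the isomorphism relation among these diffeomorphisms is Borel.

\end{document}
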